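\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\BE}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\mathsf g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\chol}{chol}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\diag}{diag}

\title{The Exact Asymptotic Sample Complexity of\\ Differentially Private Gaussian Covariance Estimation}
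\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the number of samples needed to estimate the covariance of an arbitrary centered $d$-dimensional Gaussian to spectral error $\alpha$ under $(\eps,\delta)$-differential privacy. It is
\[
\pi\sqrt{\tfrac23}\cdot\frac{d^{3/2}}{\kappa(\eps)\,\log\frac{1+\alpha}{1-\alpha}},
\qquad\text{where }\ \kappa=(e^\eps-1)\,\BE(\sg-\kappa)_+,\quad \sg\sim\cN(0,1).
\]
This holds for bounded $\eps$, for $\delta=o(\eps/\sqrt d)$, and for every $\alpha\ge \mathrm{polylog}(d/\delta)/\sqrt d$ that stays away from $1$. It sharpens the $\tilde\Omega(d^{3/2}/(\alpha\eps))$ lower bound of Narayanan, and the corresponding upper bounds, to a threshold: slightly more samples give success probability $2/3$, and slightly fewer force it to $o(1)$.

More generally, we characterize the possible limiting spectra of the relative error of a private estimator. After normalization, they are exactly the densities $\rho$ with $\int\rho^3\le1$.
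\end{abstract}

\section{Introduction}\label{sec:intro}

A covariance matrix is often the first thing one estimates from high-dimensional data, because it is needed to precondition the data for later tasks. The natural guarantee for this purpose is \emph{spectral error} $\alpha$: from i.i.d.\ samples $X_1,\dots,X_n\sim\cN(0,\Sigma)$, with $\Sigma\succ0$ unknown and unrestricted, find $\hat\Sigma$ such that
\begin{equation}\label{eq:goal}
(1-\alpha)\Sigma\preccurlyeq\hat\Sigma\preccurlyeq(1+\alpha)\Sigma .
\end{equation}
When the samples describe people, we also want the estimate to reveal little about any one of them.

\begin{defn}[\cite{DMNS06}]
A randomized algorithm $M$ on $(\BR^d)^n$ is \emph{$(\eps,\delta)$-differentially private} ($(\eps,\delta)$-DP) if $\BP(M(X)\in O)\le e^\eps\,\BP(M(X')\in O)+\delta$ for every event $O$, whenever $X'$ is obtained from $X$ by replacing one point.
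\end{defn}

The \emph{sample complexity} is the least $n$ for which some $(\eps,\delta)$-DP algorithm achieves \eqref{eq:goal} with probability at least $2/3$ for every $\Sigma$. The algorithms of \cite{KLSU19,BHS23} give the upper bound $\tilde O(d/\alpha^2+d^{3/2}/(\alpha\eps))$. Kamath, Mouzakis and Singhal \cite{KMS22} proved a corresponding lower bound for $\alpha=O(1/\sqrt d)$. Narayanan \cite{Nar23} extended it, up to logarithmic factors, to all $\alpha$ below a small constant, assuming $\delta\le\eps^2/d^2$. Portella and Harvey \cite{PH24} obtained a lower bound without logarithmic losses for the expected squared Frobenius error, assuming $\delta\le1/(3n\log(en))$.

These results describe the order of growth. They leave open whether the sample complexity has a sharp threshold, where it lies, and what the error of an optimal estimator looks like.

\subsection{This work}

We answer these three questions. Let $\sg\sim\cN(0,1)$, and let $\kappa=\kappa(\eps)$ be the unique solution of
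\begin{equation}\label{eq:kappa}
\kappa=(e^\eps-1)\,\BE(\sg-\kappa)_+ .
\end{equation}
We have $\kappa\sim\eps/\sqrt{2\pi}$ as $\eps\to0$, and $\kappa(1)\approx0.397$. For $\ell>0$, put
\[
n_\star(\ell):=\pi\sqrt{\tfrac23}\cdot\frac{d^{3/2}}{\kappa(\eps)\,\ell}.
\]

\begin{theorem}[Informal, see Theorem~\ref{thm:spectral}]\label{thm:intro1}
Let $\eps=O(1)$, $\delta=o(\eps/\sqrt d)$ and $\mathrm{polylog}(d/\delta)/\sqrt d\le\alpha\le1-\Omega(1)$. As $d\to\infty$, the sample complexity for spectral error $\alpha$ is
\[
(1+o(1))\; n_\star\!\left(\log\frac{1+\alpha}{1-\alpha}\right).
\]
With any fixed fraction fewer samples, every private algorithm succeeds with probability $o(1)$ on some $\Sigma$.
\end{theorem}

For example, the threshold is about $5.87\,d^{3/2}$ when $\eps=1$ and $\alpha=1/2$. It is asymptotic to $\frac{\pi^{3/2}}{\sqrt3}\cdot\frac{d^{3/2}}{\alpha\eps}$ when $\alpha,\eps\to0$. The lower bound holds for arbitrarily small $\alpha$ as well.

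Theorem~\ref{thm:intro1} comes from a description of the whole error. Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $\Sigma^{-1}\hat\Sigma$. The \emph{error spectrum at scale $\ell$}, denoted $\mu_\ell(\hat\Sigma,\Sigma)$, is the empirical distribution of the numbers $\ell^{-1}\log\lambda_j$.

\begin{theorem}[Informal, see Theorem~\ref{thm:spectra}]\label{thm:intro2}
In the same regime, let $n=n_\star(\ell)$. A probability measure is the limiting error spectrum of some private estimator if and only if it has a density $\rho$ with $\int\rho^3\le1$.
\end{theorem}

\paragraph{Implications:}
First, the shortest interval that supports such a density has length $1$, and the density is then uniform. So the optimal error for \eqref{eq:goal} has evenly spread log-eigenvalues, unlike the semicircular spectrum of Gaussian noise. The semicircle is optimal for the Frobenius norm of the logarithmic error, and Corollary~\ref{cor:schatten} gives the sharp constant for every Schatten norm.

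Second, the threshold does not depend on $\delta$. For constant $\alpha$, the condition $\delta=o(\eps/\sqrt d)$ cannot be relaxed to $O(\eps/\sqrt d)$. Indeed, the empirical covariance of a random $\delta$-fraction of the data is $(0,\delta)$-DP and needs only $O(d/(\alpha^2\delta))$ samples.

\paragraph{What remains open:}
We do not find the leading constant for $\alpha\le\mathrm{polylog}(d/\delta)/\sqrt d$. For constant $\eps$, this is where the non-private term $d/\alpha^2$ starts to matter. Our algorithm is not claimed to be efficient. It also declines to answer with a constant probability below $1/3$, and we do not know whether the same threshold holds for success probability close to $1$.

\subsection{Additional related work}

Our lower bound is a fingerprinting argument \cite{BUV14}. Like \cite{CWZ23,PH24}, it uses a score statistic and integration by parts. The use of the triangular group goes back to James and Stein \cite{JS61}. Up to a constant, $\int\rho^3$ is Voiculescu's free Fisher information \cite{Voi93}. Our smoothing argument adapts a standard computation for it \cite[Chapter 8]{MS17}, and the three-term identity for $\coth$ is familiar from the Calogero--Sutherland model \cite{Sut71}.

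Designing bounded privacy noise by minimizing Fisher information was proposed by Farokhi and Sandberg \cite{FS19}. Two-valued likelihood ratios appear in the staircase mechanisms of \cite{KOV16}. The last step of our algorithm draws on two known ideas: enforcing privacy by inspecting large subsets of the input (see \cite{LRSS25} and its references), and using subsampling to upgrade a weaker guarantee to differential privacy \cite{LQS12}. Rates for other covariance problems have recently been studied under pure privacy \cite{dN25,Pure26} and for vertically distributed data \cite{Vert26}.

\subsection{Roadmap}

Section~\ref{sec:overview} outlines the arguments and Section~\ref{sec:prelim} collects tools. Section~\ref{sec:lower} proves the lower bound and Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:sharp} deduces the two theorems above. Routine estimates are in Appendix~\ref{sec:app}.

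\section{Proof Overview}\label{sec:overview}

\paragraph{The lower bound:}
Write $\Sigma=LL^\top$, and whiten both the samples and the estimate: $z_i=L^{-1}X_i$ and $N=L^{-1}\hat\Sigma L^{-\top}$. We use the statistics
\[
Z_i=\tfrac12\langle\Psi(N),\,z_iz_i^\top-I\rangle .
\]
The statistics of \cite{Nar23,PH24} are linear in the estimate, whereas our $\Psi$ is not. The constant in the threshold comes from three steps. First, a sharp form of the usual privacy comparison gives $\BE Z_i\le\kappa\,\BE\|\Psi\|_F/\sqrt2$, up to lower-order terms. Second, under a prior that is almost invariant under triangular changes of basis, $\BE\sum_iZ_i$ is essentially the expectation of a divergence $\cD\Psi$. Third, we construct $\Psi$ so that, to leading order and for every $N$,
\[
\cD\Psi\ \ge\ \frac{\pi d^{3/2}}{\sqrt3\,\ell}\Big(\int\rho^3\Big)^{1/2}\|\Psi\|_F,
\]
where $\rho$ is a smoothing of the error spectrum. The factor $\|\Psi\|_F$ cancels.

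\paragraph{The algorithm:}
We draw the noise first. It is a rotation-invariant matrix $UU^\top$ with a prescribed spectrum, and it has a score matrix $G$. We then form a weighted empirical covariance $S$ and output the triangular matrix $B$ with $BSB^\top=UU^\top$. With equal weights, the privacy loss of a sample would be approximately Gaussian, and its tail would cost a factor $\sqrt{\log(1/\delta)}$. Instead, the weight of each sample cancels its correlation with $G$ and replaces it by a fresh draw from a density $h\phi$, where $\phi$ is the standard normal density. On Gaussian data, adding the sample then multiplies the output density by at most about $\sup h$.

This guarantee is one-sided and holds only for typical data. Taking a pointwise minimum over large subsets extends it to all data, and subsampling makes it two-sided. The best $h$ is a step function with its jump at $\kappa$, which matches the lower bound.

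\section{Preliminaries}\label{sec:prelim}

We write $\langle A,B\rangle=\Tr(A^\top B)$, and $\|\cdot\|_{op},\|\cdot\|_F,\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The leading $j\times j$ block of $A$ is $A_{[j]}$, and $x_{[j]}$ denotes the first $j$ coordinates of $x$. Divided differences are written $v[a,b]=\frac{v(a)-v(b)}{a-b}$, with $v[a,a]=v'(a)$. The Wasserstein distance is $W_1$. Any output that is not positive definite is replaced by $I$. We use $\kappa\asymp\eps$ for bounded $\eps$.

\paragraph{Triangular matrices:}
Let $\cT$ be the group of lower triangular matrices with positive diagonal. For $A\succ0$, let $\chol(A)\in\cT$ be its Cholesky factor. For symmetric $H$, let $\tri(H)$ be the lower triangular $E$ with $E+E^\top=H$. Densities on $\cT$ are taken with respect to the right Haar measure $\prod_jU_{jj}^{-(d-j+1)}dU$. The map $U\mapsto UU^\top$ has Jacobian $2^d\prod_jU_{jj}^{d-j+1}$.

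Since $\cT$ is solvable, it is amenable and has Reiter's property \cite{Pat88}. That is, for each compact $K\subset\cT$ and $\eta>0$, there is a random $L\in\cT$ such that $L$ and $LA$ are within total variation distance $\eta$ for all $A\in K$.

\begin{lemma}\label{lem:chol}
There are absolute constants $c,C$ such that, if $H,H'$ are symmetric with operator norms at most $c/\log^2(2d)$, then $\|\chol(I+H)-\chol(I+H')\|\le C\log(2d)\|H-H'\|$ in each of the three norms.
\end{lemma}

\begin{lemma}\label{lem:matfun}
Let $\varphi\in C_c^\infty(\BR)$ act on symmetric matrices. Then $\|D\varphi(A)[H]\|\le C_\varphi\|H\|$ in each of the three norms, and
\[
\|D^2\varphi(A)[H,H']\|_{op}\le C_\varphi\|H\|_{op}\|H'\|_{op},\qquad
\|D^2\varphi(A)[H,H']\|_*\le C_\varphi\|H\|_F\|H'\|_F .
\]
\end{lemma}

\paragraph{Random matrices with a given spectrum:}
Let $\varrho$ be a smooth density on $\BR$ whose support is a compact interval. Fix a smooth $V$ such that $V(u)\ge\int\log|u-v|\,\varrho(v)\,dv$, with equality exactly on that interval, and $V(u)=u^2$ for large $|u|$. Let $\Xi$ be a random symmetric matrix with Lebesgue density proportional to $e^{-d\Tr V(\Xi)}$. By the Euler--Lagrange conditions, its equilibrium measure is $\varrho$. The following is the real symmetric case of \cite[Proposition 2.1]{BG13} and of the concentration theorem for $\beta$-ensembles in \cite{MM14}.

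\begin{theorem}[\cite{BG13,MM14}]\label{thm:ensemble}
For every $\eta>0$ there are $c,C>0$ such that the following holds for large $d$, with probability at least $1-e^{-cd}$. All eigenvalues of $\Xi$ are within $\eta$ of the support of $\varrho$, and their empirical distribution is within $C\sqrt{(\log d)/d}$ of $\varrho$ in $W_1$.
\end{theorem}

\begin{lemma}\label{lem:cubic}
Let $\cK(u,v)=(1+\ell u)(1+\ell v)V'[u,v]$. Then
\[
\iint\cK(u,v)\varrho(u)\varrho(v)\,du\,dv=\frac{2\pi^2}{3}\int(1+\ell u)^2\varrho(u)^3\,du-\frac{\ell^2}{3}.
\]
\end{lemma}

Lemmas~\ref{lem:chol}, \ref{lem:matfun} and \ref{lem:cubic} are proved in Appendix~\ref{sec:app}.

\paragraph{Comparing distributions:}
For sub-probability measures, let $\cH_b(P\|Q)=\sup_O(P(O)-bQ(O))$. For densities this is $\int(P-bQ)_+$, which is at most the $P$-mass of the set where $P>bQ$. It cannot increase when the same partially defined map is applied to both measures, and
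\begin{equation}\label{eq:chain}
\cH_{bb'}(P\|Q)\le\cH_b(P\|P')+b\,\cH_{b'}(P'\|Q).
\end{equation}

\section{Lower Bound for the Error Spectrum}\label{sec:lower}

\subsection{Setup and assumptions}

Let $K_\tau(u)=\frac{\tau}{\pi(u^2+\tau^2)}$ be the Cauchy density. For a probability measure $\mu$, put $\cI_\tau(\mu)=\int(K_\tau*\mu)^3$.

\begin{theorem}\label{thm:lower}
Fix $\eta,\tau\in(0,1)$ and $C_1\ge1$. Let $0<\eps,\ell\le C_1$, $\delta\ge0$ and $n\le n_\star(\ell)$. For every $(\eps,\delta)$-DP mechanism $M$ there is $\Sigma\succ0$ such that, for $X\sim\cN(0,\Sigma)^{\otimes n}$,
\[
\BP\Big(\cI_\tau\big(\mu_\ell(M(X),\Sigma)\big)\ge1+\eta\Big)\le C\Big(d^{-1/4}+\frac{\delta\sqrt d}{\eps}\Big),
\]
where $C$ depends only on $\eta,\tau,C_1$.
\end{theorem}

In this section, constants may depend on $\eta,\tau,C_1$, and we may assume that $d$ is large. Write $\Sigma=LL^\top$ with $L\in\cT$, and set $z_i=L^{-1}X_i$ and $N=L^{-1}M(X)L^{-\top}$. Let $N$ have eigenvalues $e^{a_j}$ and orthonormal eigenvectors $q_j$. Let $\cI(N)$ be the value of $\cI_\tau$ on the empirical distribution of the $a_j/\ell$. This is the quantity in the theorem.

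\paragraph{Fingerprinting statistics:}
Define
\[
c(u)=\tfrac12\coth(u/2),\qquad \Gamma(u)=c(u)-\frac1u+\frac{u}{u^2+4\tau^2\ell^2}.
\]
The function $\Gamma$ is smooth and odd, with $|\Gamma|\le C/\ell$ and $|\Gamma'|\le C/\ell^2$. Put
\[
F_j=\sum_l\Gamma(a_j-a_l),\qquad F=\sum_jF_jq_jq_j^\top,\qquad D_0=\diag\Big(\frac{d+1-2j}{2}\Big)_{j\le d},\qquad A=F+D_0 .
\]
The matrix $F$ is smooth in $N$, being a partial trace of $\Gamma(\log N\otimes I-I\otimes\log N)$. Fix a smooth $\chi_0:\BR\to[0,1]$ that vanishes below $1+\eta/2$ and equals $1$ from $1+\eta$ on. Finally, let
\[
\chi=\chi_0(\cI(N)),\qquad\Psi(N)=\chi A,\qquad Z_i=\tfrac12\langle\Psi(N),z_iz_i^\top-I\rangle .
\]
Note that $\|A\|_{op}\le\beta:=Cd/\ell$ for every $N$.

\subsection{Upper bound on the statistics}

\begin{lemma}\label{lem:privacy}
For every $L$ and $i$, we have $\BE Z_i\le\frac{\kappa}{\sqrt2}\,\BE\|\Psi(N)\|_F+C\beta(\eps d^{1/4}+\delta d)$.
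\end{lemma}

\begin{proof}
For fixed $N$, let $Y_N(w)=\frac12\langle\Psi(N),ww^\top-I\rangle$ and $\sigma=\|\Psi(N)\|_F/\sqrt2\le\beta\sqrt d$. (If $\sigma=0$, all quantities below are taken to be zero.) For $w\sim\cN(0,I)$, this is a weighted sum of independent centered chi-squares, with variance $\sigma^2$ and fourth moment at most $15\sigma^4$. Hence $\BE_w|Y_N|\ge\sigma/\sqrt{15}$. The $L^1$ Berry--Esseen theorem \cite{CGS11} bounds the $W_1$ distance to the normal law by a constant times the sum of the third absolute moments of the summands, divided by $\sigma^2$. So $W_1(Y_N,\sigma\sg)\le C\beta$.

Clip $Y_N$ to $[-\sigma d^{1/4},\sigma d^{1/4}]$ and subtract its mean, obtaining $\bar Y_N$. The remainder $r_N=Y_N-\bar Y_N$ has mean zero, and
\[
\BE_w|r_N|\le\sigma d^{-1/4}\le\beta d^{1/4},\qquad |r_N(w)|\le C\beta(\|w\|^2+d).
\]
Let $t_N\ge0$ solve $t=(e^\eps-1)\BE_w(\bar Y_N-t)_+$. The right side is nonincreasing in $t$, and $W_1(\bar Y_N,\sigma\sg)\le C\beta d^{1/4}$. Evaluating it at $\kappa\sigma$ and using \eqref{eq:kappa} gives
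\begin{equation}\label{eq:tN}
t_N\le\kappa\sigma+C\eps\beta d^{1/4}.
\end{equation}
Let $m^\pm_N=\BE_w(\bar Y_N-t_N)_\pm$. Then $m^-_N=m^+_N+t_N=e^\eps m^+_N$. Also $m^-_N\ge\frac12\BE_w|\bar Y_N|\ge\sigma/10$ and $t_N\le2\sigma d^{1/4}$. Therefore
\[
\Phi(N,w,w'):=\frac{(\bar Y_N(w)-t_N)_+\,(\bar Y_N(w')-t_N)_-}{m^-_N}\in[0,C\beta d].
\]

Now let $z=z_i$, let $z'$ be an independent copy, and let $N'$ be the result of running $M$ with $z'$ in place of $z$. Applying privacy conditionally on all the samples gives
\[
\BE\,\Phi(N,z,z')\le e^\eps\,\BE\,\Phi(N',z,z')+C\delta\beta d .
\]
On the left, $z'$ is independent of $(N,z)$, so the left side is $\BE(\bar Y_N(z)-t_N)_+$. On the right, $z$ is independent of $(N',z')$, so the first term is $\BE(\bar Y_{N'}(z')-t_{N'})_-$. Since $(N',z')$ has the law of $(N,z)$, we obtain $\BE\bar Y_N(z)\le\BE t_N+C\delta\beta d$.

For the remainder, apply privacy to the positive and negative parts separately and use $\BE\,r_{N'}(z)=0$. This gives
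\[
\BE\,r_N(z)\le(e^\eps-1)\BE|r_{N'}(z)|+C\delta\beta\,\BE(\|z\|^2+d)\le C\beta(\eps d^{1/4}+\delta d).
\]
Adding the two bounds and using \eqref{eq:tN} proves the lemma.
\end{proof}

\subsection{Lower bound on the statistics}

Let $(H_b)$ be the standard orthonormal basis of the symmetric matrices, and let $E_b=\tri(H_b)$. For a smooth function $\Psi$ with symmetric matrix values, define
\[
\cD\Psi(N)=\sum_b\big\langle D\Psi(N)[E_bN+NE_b^\top],\,H_b\big\rangle .
\]
We first record the derivatives involved. By continuity, we may assume that the $a_j$ are distinct. Write $E=\tri(H)=H/2+K$ with $K$ skew-symmetric, and let $\tilde H_{jl}=q_j^\top Hq_l$. First-order perturbation theory shows that, in the direction $EN+NE^\top$, the derivative of $a_j$ is $\tilde H_{jj}$ and the derivative of $F$ is
\begin{equation}\label{eq:DF}
KF-FK+\sum_{j,l}\frac{\partial F_j}{\partial a_l}\tilde H_{ll}\,q_jq_j^\top+\sum_{j\ne l}c(a_j-a_l)(F_j-F_l)\tilde H_{jl}\,q_jq_l^\top .
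\end{equation}
Also $|\partial\cI/\partial a_j|\le C/(d\ell)$. Since $\Gamma$ is bounded and Lipschitz, for fixed parameters the derivatives of $\Psi$ in these directions are bounded uniformly in $N$.

\begin{lemma}\label{lem:prior}
There is a prior on $L$ under which $\BE\sum_iZ_i\ge\BE\,\cD\Psi(N)-1$.
\end{lemma}

\begin{proof}
Let $u_b(L)=\BE[\langle\Psi(N),H_b\rangle\mid L]$, and let $\dot u_b(L)$ be the derivative of $u_b(Le^{tE_b})$ at $t=0$. Along this curve the log-likelihood of the data has derivative $\frac12\sum_i\langle H_b,z_iz_i^\top-I\rangle$, and $N$ has derivative $-(E_bN+NE_b^\top)$. So $u_b$ and $\dot u_b$ are bounded, and
\[
\sum_b\dot u_b(L)=\BE\Big[\sum_iZ_i-\cD\Psi(N)\,\Big|\,L\Big].
\]
Apply Reiter's property to the set $\{e^{tE_b}:0\le t\le1,\text{ all }b\}$, with tolerance $\eta'$. Then $\BE\,\dot u_b(L)$ is within $2\eta'\|\dot u_b\|_\infty$ of
$\int_0^1\BE\,\dot u_b(Le^{tE_b})\,dt=\BE[u_b(Le^{E_b})-u_b(L)]$.
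The latter is at most $2\eta'\|u_b\|_\infty$ in absolute value. Take $\eta'$ small enough.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $\cJ=\pi^2d^3/(3\ell^2)$. For every $N\succ0$,
\[
2\,\cD A-\|A\|_F^2\ \ge\ \cJ\cdot\cI(N)-Cd^2/\ell^2 .
\]
\end{lemma}

\begin{proof}
Let $c_j=\sum_{l\ne j}c(a_j-a_l)$ and $r_j=\sum_{l\ne j}(a_j-a_l)^{-1}$. For the basis element $H=(e_je_l^\top+e_le_j^\top)/\sqrt2$ with $j>l$, one has $HK-KH=\frac12(e_le_l^\top-e_je_j^\top)$. These commutators sum to $D_0$. Hence \eqref{eq:DF} gives
\[
\cD A=\cD F=\langle F,D_0\rangle+\sum_j\frac{\partial F_j}{\partial a_j}+\sum_jc_jF_j .
\]
The middle sum is $O(d^2/\ell^2)$. Let $\nu$ be the empirical distribution of the $a_j$, let $s=\tau\ell$, and put $v(a)=\int\frac{a-a'}{(a-a')^2+4s^2}\,d\nu(a')$. Then $F_j=c_j-r_j+d\,v(a_j)$. The term $\langle F,D_0\rangle$ cancels, leaving
\begin{equation}\label{eq:expand}
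2\cD A-\|A\|_F^2=\Big[\sum_j(c_j^2-r_j^2)-\|D_0\|_F^2\Big]+\sum_j\big(2d\,r_jv(a_j)-d^2v(a_j)^2\big)+O(d^2/\ell^2).
\end{equation}

Write $c_{jl}=c(a_j-a_l)$. For distinct indices, $c_{jl}c_{jm}+c_{lj}c_{lm}+c_{mj}c_{ml}=\frac14$. The same expression with $1/u$ in place of $c(u)$ vanishes. Since $c(u)^2\ge u^{-2}$, it follows that $\sum_j(c_j^2-r_j^2)\ge d(d-1)(d-2)/12$. As $\|D_0\|_F^2=d(d^2-1)/12$, the bracket in \eqref{eq:expand} is at least $-d^2/4$.

By symmetrization, the other sum in \eqref{eq:expand} equals
\begin{equation}\label{eq:free}
d^3\Big(\iint v[a,a']\,d\nu\,d\nu-\int v^2\,d\nu\Big)+O(d^2/\ell^2).
\end{equation}
Let $\cG(w)=\int(w-a)^{-1}d\nu(a)$ and write $\cG(x+is)=y(x)-i\pi\rho_s(x)$. Then $\rho_s=K_s*\nu$ and $v=K_s*y$. Since $K_s(x-a)=-\frac1\pi\operatorname{Im}(x+is-a)^{-1}$, taking divided differences in $a$ gives
\[
\iint v[a,a']\,d\nu\,d\nu=-\frac1\pi\int y(x)\operatorname{Im}\big(\cG(x+is)^2\big)\,dx=2\int y^2\rho_s .
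\]
Jensen's inequality gives $\int v^2d\nu\le\int y^2\rho_s$. By contour integration $\int\cG(x+is)^3dx=0$, and the imaginary part of this identity is $\int y^2\rho_s=\frac{\pi^2}{3}\int\rho_s^3$. Finally, $\int\rho_s^3=\cI(N)/\ell^2$ by scaling. So the main term of \eqref{eq:free} is at least $\cJ\cdot\cI(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By the product rule,
\[
\cD\Psi=\chi\,\cD A+\sum_j\frac{\partial\chi}{\partial a_j}\,q_j^\top Aq_j=\chi\,\cD A+O(d/\ell^2).
\]
Wherever $\chi>0$ we have $\cI(N)\ge1+\eta/2$. Lemma~\ref{lem:pointwise} and the inequality $\cJ+\|A\|_F^2\ge2\sqrt\cJ\|A\|_F$ therefore give
\[
\cD\Psi\ge\sqrt\cJ\,\|\Psi\|_F+\tfrac\eta4\cJ\chi-Cd^2/\ell^2 .
\]
The hypothesis $n\le n_\star(\ell)$ says exactly that $n\kappa/\sqrt2\le\sqrt\cJ$. So, under the prior of Lemma~\ref{lem:prior}, Lemma~\ref{lem:privacy} yields
\[
\tfrac\eta4\cJ\,\BE\chi\le Cn\beta(\eps d^{1/4}+\delta d)+Cd^2/\ell^2\le C\cJ\Big(d^{-1/4}+\frac{\delta\sqrt d}\eps\Big).
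\]
Some value of $L$ satisfies the same bound, and $\chi=1$ on the event in the theorem.
\end{proof}

\section{Upper Bound for the Error Spectrum}\label{sec:alg}

\subsection{Setup and assumptions}

Let $C_0$ be a sufficiently large absolute constant, and put $\Lambda=\log(d/\delta)$. A sequence of positive parameters $(d,\eps,\delta,\ell)$ with $d\to\infty$ is \emph{admissible} if
\[
\eps=O(1),\qquad \delta=o(\eps/\sqrt d),\qquad \Lambda^{C_0}/\sqrt d\le\ell=O(1).
\]

\begin{theorem}\label{thm:upper}
Fix $\eta>0$ and a smooth density $\rho$ whose support is a compact interval. Along an admissible sequence, let $d$ be large and $n\ge(1+\eta)(\int\rho^3)^{1/2}n_\star(\ell)$. Then some $(\eps,\delta)$-DP mechanism $M$ has the following property for every $\Sigma\succ0$. With probability at least $2/3$, the measure $\mu_\ell(M(X),\Sigma)$ is within $\eta$ of $\rho$ in $W_1$, and is supported within distance $\eta$ of the support of $\rho$.
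\end{theorem}

It suffices to treat small $\eta$, with $1+O(\eta)$ in place of $1+\eta$. Passing to subsequences, we assume $\ell\to\ell_*$ and $\eps\to\eps_*$. Either limit may be zero. Implicit multiplicative constants may depend on $\rho,\eta,\ell_*,\eps_*$.

\paragraph{The noise:}
Let $\varrho$ be the image of $\rho$ under $a\mapsto(e^{-\ell_*a}-1)/\ell_*$, read as $-a$ if $\ell_*=0$. Take $V$ and $\Xi$ as in Section~\ref{sec:prelim}, and let $U=\chol(I+\ell\Xi)$. Here and below, the procedure aborts if a Cholesky factor does not exist, so its output law is a sub-probability measure. The density of $U$ is $f(U)=f_0(UU^\top)$, where
\[
f_0(W)\propto\exp\Big(-d\Tr V\big(\tfrac{W-I}{\ell}\big)\Big)\prod_{j=1}^d\det W_{[j]} .
\]
Differentiation gives $\nabla\log f_0(UU^\top)=U^{-\top}G(U)U^{-1}$, with
\begin{equation}\label{eq:G}
G(U)=\diag(d,d-1,\dots,1)-\frac d\ell\,\varphi\Big(\frac{U^\top U-I}{\ell}\Big),\qquad\varphi(u)=(1+\ell u)V'(u).
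\end{equation}
Define $\gamma>0$ and $\varsigma$ by
\[
\gamma^2=\frac{2\pi^2d^3}{3\ell^2}\int(1+\ell u)^2\varrho(u)^3\,du,\qquad\varsigma=\frac{\sqrt\gamma}{d}.
\]
A change of variables shows that the integral tends to $\int\rho^3$. So our target is $n=(1+O(\eta))\gamma/\kappa$. We will repeatedly use
\begin{equation}\label{eq:scales}
\gamma\asymp\frac{d^{3/2}}\ell,\qquad\frac d{\ell^2}\asymp\frac{\gamma^2}{d^2},\qquad d^{-1/2}\lesssim\sqrt{d/\gamma}\asymp\ell\varsigma,\qquad\varsigma\lesssim\Lambda^{-C_0/2}.
\end{equation}

\paragraph{The weights:}
Let $\phi$ be the density of $\sg$. Equation~\eqref{eq:kappa} is equivalent to
\[
\frac{\kappa}{e^\eps-1}=\frac{\BE[\sg\mid\sg>\kappa]}{\BP(\sg>\kappa)^{-1}+e^\eps-1}.
\]
The right side is continuous in $\eps\ge0$, with $\kappa(0)=0$, and $\BP(\sg>\kappa)^{-1}\ge2$. By smoothing the step function $\mathbf 1[u>\kappa(\eps_*)]/\BP(\sg>\kappa(\eps_*))$, we can therefore fix $h>0$ and constants $b>b_0>\max(2,\sup h)$ with the following properties. The function $\log h$ and its first two derivatives are bounded, $k:=h\phi$ is a probability density with mean $\bar\xi>0$, and for large $d$,
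\begin{equation}\label{eq:theta}
\theta\,\bar\xi\ge(1-\eta)\kappa,\qquad\text{where }\ \theta:=\frac{e^\eps-1}{b+e^\eps-1}.
\end{equation}

\paragraph{The base estimator:}
Let $m=\gamma/\bar\xi$. Designate $\lceil m/\theta\rceil$ indices as \emph{main} and $\lceil\eta m/\theta\rceil$ others as \emph{pilot}, and discard the rest. By \eqref{eq:theta}, this uses $(1+O(\eta))\gamma/\kappa$ samples. For a set $R$ of indices, with main part $R_1$ and pilot part $R_0$, proceed as follows.
\begin{enumerate}
\item Compute $L_0=\chol\big(\frac1{\eta m}\sum_{j\in R_0}X_jX_j^\top\big)$. For $j\in R_1$, let $s_j=L_0^{-1}X_jX_j^\top L_0^{-\top}-I$.
\item Draw $U$, and independent $\xi_j\sim k$ for $j\in R_1$. Set
\[
g_j(U)=\langle G(U),s_j\rangle/\gamma,\qquad\zeta_j=\xi_j-g_j(U),\qquad S=\frac1\gamma\sum_{j\in R_1}\zeta_jX_jX_j^\top .
\]
\item Output $B=U\chol(S)^{-1}\in\cT$, which represents the estimate $\hat\Sigma=(B^\top B)^{-1}$.
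\end{enumerate}
Given the data, $(U,\zeta)$ has density
\[
p(U,\zeta)=f(U)\prod_{j\in R_1}k\big(\zeta_j+g_j(U)\big).
\]
Since $S$ is a function of $\zeta$ and the data, $B$ has a sub-probability density on $\cT$, which we call $P_R$.

Replacing each $X_j$ by $AX_j$, for $A\in\cT$, leaves $\zeta$ unchanged and replaces $B$ by $BA^{-1}$. So \emph{we may assume $\Sigma=I$ when analyzing Gaussian data}.

Call $R$ \emph{regular} if $|R_1|$ and $|R_0|$ are within $\Lambda\sqrt\gamma$ of $m$ and $\eta m$. An event is \emph{very likely} if, for large $d$, it fails with probability at most $d^Ce^{-\Lambda^3}$. We write $Y\prec y$, or $Y=O_\prec(y)$, if $|Y|\le\Lambda^Cy$ is very likely. In both definitions $C$ is absolute and does not depend on $C_0$. Thus $O_\prec(\varsigma)$ terms are very likely $o(1)$.

\subsection{Stability and accuracy}

Throughout this subsection, $R$ is regular. The first lemma is proved in Appendix~\ref{sec:app}.

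\begin{lemma}\label{lem:typical}
The following hold.
\begin{enumerate}
\item[(a)] Very likely, $\|G(U)\|_{op}\lesssim d/\ell$, and every lower triangular $E$ with $\|E\|_F\le\ell d^{-1/4}$ satisfies
\[
\log f(U(I+E))-\log f(U)=\langle G(U),E+E^\top\rangle+O(d\ell^{-2}\|E\|_F^2).
\]
On the same event, $G(U(I+E))-G(U)$ has norm $O(d\ell^{-2}\|E\|)$, for both the Frobenius and the nuclear norm. It differs from its linearization in $E$ by $O(d\ell^{-3}\|E\|_F^2)$ in nuclear norm.
\item[(b)] With sums over $j\in R_1$,
\[
\|L_0-I\|_{op}\prec\sqrt{d/\gamma},\qquad\sup_{\|Q\|_F\le1}\sum_j\langle Q,s_j\rangle^2\prec d^2,\qquad\Big\|\sum_j(\log k)'(\xi_j)\,s_j\Big\|_{op}\prec\sqrt{\gamma d}.
\]
\item[(c)] Let $T\subseteq R_1$. Let $Q$ be symmetric, with $\|Q\|_*\prec\gamma/d$ and $(Q,L_0)$ independent of $(X_j,\xi_j)_{j\in T}$. If $\Delta_j=\langle Q,s_j\rangle/\gamma$, or if $\Delta_j=\langle Q,s_j+I\rangle/\gamma$, then $\sum_{j\in T}\log\frac{k(\xi_j+\Delta_j)}{k(\xi_j)}\prec\varsigma$.
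\end{enumerate}
\end{lemma}

One sample changes $S$ by about $d/\gamma$ in Frobenius norm. The next lemma shows that any smaller change is almost invisible in the output.

\begin{lemma}\label{lem:stable}
Let $0<r\le1$, and let $E$ be a lower triangular matrix, determined by the data and $\zeta$, with $\|E\|_F\le rd/\gamma$. Then
\[
\log\frac{p(U(I+E),\zeta)}{p(U,\zeta)}\prec r .
\]
Also, for any symmetric $\Theta$ independent of $U$,
\begin{equation}\label{eq:score}
\langle G(U),\Theta\rangle/\gamma\prec\|\Theta\|_F/d .
\end{equation}
\end{lemma}

\begin{proof}
For $\|E\|_F\le d/\gamma$, write $|E|=\gamma\|E\|_F/d$ and $Q=G(U(I+E))-G(U)$. The change in $g_j$ is $\Delta_j=\langle Q,s_j\rangle/\gamma$. By Lemma~\ref{lem:typical} and \eqref{eq:scales}, $\|\Delta\|_2\prec|E|$. Since $(\log k)''$ is bounded,
\[
\sum_j\log\frac{k(\xi_j+\Delta_j)}{k(\xi_j)}=\frac1\gamma\Big\langle Q,\sum_j(\log k)'(\xi_j)s_j\Big\rangle+O_\prec(|E|^2).
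\]
Replacing $Q$ by its linearization costs $O_\prec(d\ell^{-3}\|E\|_F^2\sqrt{d/\gamma})=O_\prec(\varsigma|E|^2)$. Adding the expansion of $\log f$ gives
\begin{equation}\label{eq:lin}
\log\frac{p(U(I+E),\zeta)}{p(U,\zeta)}=\mathcal L(E)+O_\prec(|E|^2),
\end{equation}
where $\mathcal L$ is a random linear functional. This holds simultaneously for all such $E$.

Now let $E$ be as in the statement. For fixed data and $\zeta$, right multiplication by $I\pm E/r$ preserves Haar measure. So $p(U(I\pm E/r),\zeta)/p(U,\zeta)$ has expectation at most $1$, and by Markov's inequality its logarithm is very likely at most $\Lambda^3$. Using both signs in \eqref{eq:lin} gives $\mathcal L(E/r)\prec1$. Applying \eqref{eq:lin} to $E$ itself proves the first claim.

For \eqref{eq:score}, use the same argument with $f$ in place of $p$ and with $E=\frac{d}{\gamma\|\Theta\|_F}\tri(\Theta)$.
\end{proof}

In particular, $g_j(U)\prec1$ and $\zeta_j\prec1$.

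\begin{lemma}\label{lem:accuracy}
We have $\|S-I\|_{op}\prec\sqrt{d/\gamma}$. Very likely, the base estimator does not abort and its error spectrum has the two properties in Theorem~\ref{thm:upper}.
\end{lemma}

\begin{proof}
Condition on $U$ and $L_0$, and write $G=G(U)$. The matrices $\zeta_jX_jX_j^\top$ are i.i.d., with mean
\[
(\bar\xi-\bar g)I-\tfrac2\gamma L_0^{-\top}GL_0^{-1},\qquad\text{where }\ \bar g=\langle G,L_0^{-1}L_0^{-\top}-I\rangle/\gamma .
\]
By \eqref{eq:score} and Lemma~\ref{lem:typical}, this is $\bar\xi I+O_\prec(d^{-1/2})$ in operator norm. Very likely $\|G\|_F\lesssim\gamma$, so $g_j$ is a quadratic polynomial in $X_j$ with bounded mean and variance. Hence $\zeta_j$ is subexponential, and $\|\BE[\zeta_j^2\|X_j\|^2X_jX_j^\top]\|_{op}\lesssim d$ by H\"older's inequality. Truncate the summands at norm $\Lambda^Cd$ and apply matrix Bernstein \cite{Tro12}. The sum deviates from its mean by $O_\prec(\sqrt{\gamma d})$. Since $|R_1|\bar\xi/\gamma=1+O(\Lambda/\sqrt\gamma)$, the first claim follows.

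The ordered eigenvalues of $B^\top B$ are therefore within factors $1+O_\prec(\ell\varsigma)$ of those of $I+\ell\Xi$. So the atoms of the error spectrum are $-\ell^{-1}\log(1+\ell u_j)+O_\prec(\varsigma)$, where the $u_j$ are the eigenvalues of $\Xi$. Theorem~\ref{thm:ensemble} and the definition of $\varrho$ finish the proof.
\end{proof}

\subsection{Deleting one sample}

\begin{proposition}\label{prop:delete}
If $i\in R$ and both $R$ and $R-i$ are regular, then $\BE_X\,\cH_{b_0}(P_R\|P_{R-i})\le d^Ce^{-\Lambda^3}$.
\end{proposition}

\begin{proof}
Let $x=X_i$. Suppose first that $i$ is a pilot index, and let $L_0'$ be the pilot factor without it. Then $L_0=L_0'A$, where $A=\chol(I+zz^\top/(\eta m))$ and $z=L_0'^{-1}x$. Deleting $i$ changes $g_j(U)$ by $\langle Q,s_j+I\rangle/\gamma$, with $Q=A^\top G(U)A-G(U)$. By Lemma~\ref{lem:chol}, $\|Q\|_*\prec(d/\ell)(d/\gamma)\lesssim\gamma/d$. By Lemma~\ref{lem:typical}(c), the two densities of $(U,\zeta)$ have ratio $e^{O_\prec(\varsigma)}$ at the sampled point. The output is the same function of $(U,\zeta)$ in both cases, so the claim follows.

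From now on, $i$ is a main index. Write $t=\zeta_i$. Let $\zeta_-$ be the other weights, and $p_-(U,\zeta_-)$ the density belonging to $R-i$. Define
\[
L_-=\chol\Big(\frac1\gamma\sum_{j\in R_1-i}\zeta_jX_jX_j^\top\Big),\qquad z=L_-^{-1}x,\qquad A_r(w)=\chol(I+rww^\top/\gamma),
\]
and abbreviate $A_r=A_r(x)$. The output on $R$ is $B=UA_t(z)^{-1}L_-^{-1}$. All probabilities below refer to the run on $R$.

\medskip\noindent\emph{Step 1: replacing $z$ by $x$.}
Let $U'=UA_t^{-1}$ and $\tilde B=U'L_-^{-1}$. At the sampled point, the density of $(B,\zeta)$ divided by that of $(\tilde B,\zeta)$ is $p(U,\zeta)/p(U(I+E),\zeta)$, where $E=A_t(z)^{-1}A_t-I$. This $E$ is determined by the data and $\zeta$. By Lemmas~\ref{lem:chol} and \ref{lem:accuracy},
\[
\|E\|_F\prec\|zz^\top-xx^\top\|_F/\gamma\prec\varsigma d/\gamma .
\]
Set $E=0$ wherever it is undefined or violates this bound. Lemma~\ref{lem:stable} then shows that the ratio is $e^{O_\prec(\varsigma)}$.

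\medskip\noindent\emph{Step 2: a reference measure.}
The triple $(U',\zeta_-,t)$ has density $p(U'A_t,\zeta)$. Compare it with
\[
p_-(U',\zeta_-)\,\phi(t-y),\qquad\text{where }\ y=y(U'):=x^\top G(U')x/\gamma .
\]
The map $(U',\zeta_-,t)\mapsto U'L_-^{-1}$ sends the first measure to the law of $\tilde B$ and the second to $P_{R-i}$. At the sampled point, their ratio is
\begin{equation}\label{eq:ratio}
\frac{f(U)}{f(U')}\cdot\frac{k(\xi_i)}{\phi(t-y)}\cdot\prod_{j\in R_1-i}\frac{k(\xi_j)}{k\big(\xi_j+\langle Q,s_j\rangle/\gamma\big)},\qquad Q=G(U')-G(U).
\end{equation}
The matrix $Q$ depends only on $U,x,\xi_i,L_0$. By Lemmas~\ref{lem:chol} and \ref{lem:typical}(a), $\|Q\|_*\prec d\ell^{-2}\cdot d/\gamma\asymp\gamma/d$. So the product in \eqref{eq:ratio} is $e^{O_\prec(\varsigma)}$ by Lemma~\ref{lem:typical}(c).

\medskip\noindent\emph{Step 3: the noise density is Gaussian along the sample.}
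For $r$ between $0$ and $t$, let
\[
\omega(r)=\log f(U'A_r)=\log f_0(U'U'^\top+rvv^\top/\gamma),\qquad v=U'x .
\]
With $x_r=A_r^{-1}x$, we have $\omega'(r)=x_r^\top G(U'A_r)x_r/\gamma$. In particular, $\omega'(0)=y$. We claim that
\begin{equation}\label{eq:omega}
\omega'(t)=g_i(U)+O_\prec(\varsigma),\qquad\sup_r|\omega''(r)+1|\prec d^{-1/2}.
\end{equation}

For the first claim, $\omega'(t)-g_i(U)=\langle G(U),\Theta_t\rangle/\gamma$, where $\Theta_r=x_rx_r^\top-s_i$. For each fixed $|r|\le\Lambda^C$, the matrix $\Theta_r$ is independent of $U$, and $\|\Theta_r\|_F\prec d\sqrt{d/\gamma}+\sqrt d\lesssim d\varsigma$. Apply \eqref{eq:score} on a grid of spacing $d^{-3}$ and take a union bound. Between grid points the error is negligible, since $\|G(U)\|_F\lesssim\gamma$ and $\|\Theta_r-\Theta_{r'}\|_F\prec d^2|r-r'|/\gamma$.

For the second claim, put $\Xi_r=\Xi-(t-r)vv^\top/(\gamma\ell)$. Differentiating $\log f_0$ twice gives
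\[
-\gamma^2\omega''(r)=\frac d{\ell^2}\,v^\top DV'(\Xi_r)[vv^\top]\,v+\sum_{j=1}^d\|(x_r)_{[j]}\|^4 .
\]
Uniformly in $r$, we have $\|\Xi_r-\Xi\|_{op}\prec d^{-1/2}$, $\|x_r-x\|\prec1$ and $\|v-Ux\|\prec1$. Thus $\|(x_r)_{[j]}\|^2=j+O_\prec(\sqrt d)$, and the last sum is $d^3/3+O_\prec(d^{5/2})$. Given $U$, the vector $Ux$ has law $\cN(0,I+\ell\Xi)$. Let $u_1,\dots,u_d$ be the eigenvalues of $\Xi$. Using Lemma~\ref{lem:matfun} and passing to the eigenbasis of $\Xi$, we get
\[
v^\top DV'(\Xi_r)[vv^\top]\,v=\sum_{j,l}\cK(u_j,u_l)\,w_j^2w_l^2+O_\prec(d^{3/2}),
\]
where $w\sim\cN(0,I)$ is independent of $\Xi$. The kernel $\cK$ is bounded and Lipschitz on the relevant compact set. Bernstein's inequality, applied first to each row and then to the outer sum, replaces $w_j^2w_l^2$ by $1$ at cost $O_\prec(d^{3/2})$. Theorem~\ref{thm:ensemble} replaces the resulting sum by $d^2\iint\cK\varrho\varrho$ at the same cost. By Lemma~\ref{lem:cubic},
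\[
\frac{d^3}{\ell^2}\iint\cK\varrho\varrho+\frac{d^3}3=\gamma^2 .
\]
This proves \eqref{eq:omega}.

\medskip\noindent\emph{Step 4: conclusion.}
Since $t\prec1$, \eqref{eq:omega} gives
\[
y=g_i(U)+t+O_\prec(\varsigma)=\xi_i+O_\prec(\varsigma),\qquad\log\frac{f(U)}{f(U')}=yt-\frac{t^2}2+O_\prec(\varsigma).
\]
Because $\phi(t-y)=\phi(y)e^{yt-t^2/2}$, the ratio \eqref{eq:ratio} equals
\[
\frac{k(\xi_i)}{\phi(y)}\,e^{O_\prec(\varsigma)}=h(\xi_i)\,e^{O_\prec(\varsigma)} .
\]
As $b_0>\sup h$, combining this with Step 1 through \eqref{eq:chain} proves the proposition.
\end{proof}

\subsection{Privacy on every dataset}

Let $J=\lceil\log(1/\delta)/\log(b/b_0)\rceil=O(\Lambda)$. Let $\pi_0,\dots,\pi_J$ be probabilities with $\pi_j$ proportional to $(b/b_0)^j$, so that $\pi_0\le\delta$. For arbitrary data and arbitrary $R$, define pointwise on $\cT$
\[
Q_R^j=\min_{T\subseteq R,\ |R\setminus T|\le j}b_0^{|R\setminus T|}P_T,\qquad Q_R=\sum_{j=0}^J\pi_jQ_R^j .
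\]
Then $Q_R\le P_R$, and $Q_R$ depends only on the points indexed by $R$. For $i\notin R$ and $j\ge1$, we have $Q^j_{R+i}\le b_0Q^{j-1}_R$. Hence, on every dataset,
\begin{equation}\label{eq:onesided}
Q_{R+i}\le b\,Q_R+\delta\,P_{R+i}.
\end{equation}

The mechanism $M$ puts each main or pilot index into $R$ independently with probability $\theta$. It then draws $B$ from the sub-probability density $\frac b{b+1}Q_R$, and returns $\bot$ with the remaining probability.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Privacy.} Let $X,X'$ differ at a main or pilot index $i$, and let $O\subseteq\cT$. The probability $w=\BP(M\in O\mid i\notin R)$ is the same for both datasets. By \eqref{eq:onesided} and the definition of $\theta$,
\[
\BP(M(X)\in O)\le(1-\theta+\theta b)w+\delta=e^\eps(1-\theta)w+\delta\le e^\eps\,\BP(M(X')\in O)+\delta .
\]
The probability of $\bot$ is always at least $\frac1{b+1}$. It differs between $X$ and $X'$ by at most $\theta\frac b{b+1}\le\frac{e^\eps-1}{b+1}$, so it changes by a factor of at most $e^\eps$. Thus $M$ is $(\eps,\delta)$-DP.

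\emph{Accuracy.} By Chebyshev's inequality, with probability $1-o(1)$ every $T\subseteq R$ with $|R\setminus T|\le J$ is regular. Fix such an $R$, and note that $|R|\lesssim d^2$. Delete the points of $R\setminus T$ one at a time, and use Proposition~\ref{prop:delete} and \eqref{eq:chain}. This gives
\[
\BE_X\int(P_R-Q_R)\le\sum_T\BE_X\,\cH_{b_0^{|R\setminus T|}}(P_R\|P_T)\le(|R|+1)^J\,Jb_0^J\,d^Ce^{-\Lambda^3}=e^{O(\Lambda^2)-\Lambda^3}=o(1).
\]
By Lemma~\ref{lem:accuracy}, $M$ therefore succeeds with probability at least $\frac b{b+1}-o(1)$, uniformly in $\Sigma$. This exceeds $2/3$ for large $d$, because $b>2$ is fixed.
\end{proof}

\section{Sharp Thresholds for Covariance Estimation}\label{sec:sharp}

We first give the formal version of Theorem~\ref{thm:intro1}. Put $\ell_\alpha=\log\frac{1+\alpha}{1-\alpha}$.

\begin{theorem}\label{thm:spectral}
\begin{enumerate}
\item[(a)] Fix $\eta,\alpha_0\in(0,1)$ and $\eps_0>0$. Let $0<\alpha\le\alpha_0$, $0<\eps\le\eps_0$, $\delta\ge0$ and $n\le(1-\eta)n_\star(\ell_\alpha)$. For every $(\eps,\delta)$-DP mechanism there is a $\Sigma$ on which \eqref{eq:goal} holds with probability at most $C(d^{-1/4}+\delta\sqrt d/\eps)$, where $C=C(\eta,\alpha_0,\eps_0)$.
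\item[(b)] If $(d,\eps,\delta,\ell_\alpha)$ is admissible, the sample complexity is $(1+o(1))\,n_\star(\ell_\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), take $\ell=\ell_\alpha/(1-\eta)$, so that $n\le n_\star(\ell)$. Under \eqref{eq:goal}, the error spectrum $\mu$ at scale $\ell$ lies in an interval of length $1-\eta$. So $K_\tau*\mu$ gives mass at least $1-\sqrt\tau$ to an interval of length $1-\eta+2\sqrt\tau$. By H\"older's inequality,
\[
\cI_\tau(\mu)\ge\frac{(1-\sqrt\tau)^3}{(1-\eta+2\sqrt\tau)^2}\ge1+\eta
\]
for small enough $\tau=\tau(\eta)$. Now apply Theorem~\ref{thm:lower}.

The lower bound in (b) follows from (a). For the upper bound, choose a smooth density supported on a compact subinterval of $(-\frac12,\frac12)$, with $\int\rho^3$ arbitrarily close to $1$. Apply Theorem~\ref{thm:upper} with $\ell=\ell_\alpha$ and small $\eta$. On success, the eigenvalues of $\Sigma^{-1}\hat\Sigma$ lie in $[e^{-\ell/2},e^{\ell/2}]$. Then $\sqrt{1-\alpha^2}\,\hat\Sigma$ satisfies \eqref{eq:goal}.
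\end{proof}

For the remaining statements, fix an admissible sequence with $n=n_\star(\ell)$. Call a probability measure $\nu$ on $\BR$ \emph{achievable} if the following holds for every weak neighborhood of $\nu$ and all large $d$. Some $(\eps,\delta)$-DP mechanism has its error spectrum at scale $\ell$ in that neighborhood with probability at least $2/3$, for every $\Sigma$. Let $\cB$ be the set of probability densities with $\int\rho^3\le1$.

\begin{theorem}\label{thm:spectra}
A probability measure is achievable if and only if it belongs to $\cB$.
\end{theorem}

\begin{proof}
For $j\ge2$, let $\mathcal O_j=\{\nu:\cI_{1/j}(\nu)>1+1/j\}$. These sets are weakly open by Fatou's lemma. They increase with $j$, because $K_\tau*K_{\tau'}=K_{\tau+\tau'}$ and convolution with a density contracts $L^3$. If $\nu$ lies in none of them, weak compactness in $L^3$ shows that $\nu\in\cB$. So every $\nu\notin\cB$ has some $\mathcal O_j$ as a neighborhood, and is not achievable by Theorem~\ref{thm:lower}.

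Conversely, consider smooth densities whose support is a compact interval and which satisfy $\int\rho^3<1$. By truncation, smoothing and slight dilation, they are weakly dense in $\cB$. Theorem~\ref{thm:upper} applies to each of them.
\end{proof}

\begin{corollary}\label{cor:schatten}
Fix $1\le p<\infty$. Let $\rho_p(a)=A_p(1-|a/r_p|^p)_+^{1/2}$, with $A_p,r_p>0$ chosen so that $\int\rho_p=\int\rho_p^3=1$. Put $c_p=(\int|a|^p\rho_p)^{1/p}$. The best bound on $(\frac1d\sum_j|\log\lambda_j|^p)^{1/p}$ that an $(\eps,\delta)$-DP mechanism can guarantee with probability $2/3$, for every $\Sigma$, is $(c_p+o(1))\ell$. In particular, the optimal value of $\|\log(\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2})\|_F$ is
\[
(1+o(1))\,\frac{d^2}{\sqrt2\,\kappa(\eps)\,n}.
\]
\end{corollary}

\begin{proof}
For $\rho\in\cB$, H\"older's inequality gives $\int(1-|a/r_p|^p)\rho\le A_p^{-2}\int\rho_p^2\rho\le A_p^{-2}$, with equality at $\rho_p$. So $\rho_p$ minimizes the $p$th absolute moment over $\cB$. For $0<c<c_p$, the set $\{\nu:\int|a|^pd\nu\le c^p\}$ is weakly compact and disjoint from $\cB$. It therefore lies in a single $\mathcal O_j$, and Theorem~\ref{thm:lower} gives the lower bound. Theorem~\ref{thm:upper}, applied to smoothed and slightly dilated copies of $\rho_p$, gives the upper bound. For $p=2$, the density $\rho_2$ is a semicircle and $c_2=\sqrt3/(2\pi)$.
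\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:app}

\subsection{Proofs from Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:chol}]
A dyadic decomposition writes $\tri(H)$ as a sum of $O(\log 2d)$ pieces. Each is obtained by restricting $H$ to diagonal blocks and multiplying on the two sides by contractions. So $\tri$ has norm at most $\beta=C\log(2d)$ for each of the three norms.

If $\|H\|_{op}\le1/(8\beta^2)$, then $E\mapsto\tri(H-EE^\top)$ maps the ball $\|E\|_{op}\le1/(4\beta)$ into itself, and is $\frac12$-Lipschitz there in each norm. Its fixed point is $\chol(I+H)-I$. The fixed points for $H$ and $H'$ satisfy $\|E-E'\|\le\beta\|H-H'\|+\frac12\|E-E'\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matfun}]
Write $\varphi(A)=\int\hat\varphi(s)e^{isA}ds$, where $\hat\varphi$ decays rapidly. The derivative of $e^{isA}$ in direction $H$ is $is\int_0^1e^{irsA}He^{i(1-r)sA}dr$. The second derivative is $-s^2$ times an average of products of $H$, $H'$ and unitary matrices. Unitary invariance and H\"older's inequality for Schatten norms give the bounds.
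\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cubic}]
Write $w(u)=1+\ell u$. On the support of $\varrho$ we have $V'(u)=\mathrm{p.v.}\int\frac{\varrho(v)}{u-v}dv$. Symmetrization gives $\int wV'\varrho=\ell/2$. Using symmetry again, and $w(v)=w(u)-\ell(u-v)$,
\[
\iint\cK\varrho\varrho=2\,\mathrm{p.v.}\iint\frac{w(u)w(v)V'(u)}{u-v}\varrho(u)\varrho(v)\,du\,dv=2\int w^2V'^2\varrho-\ell^2 .
\]
The transform $\cG(z)=\int\frac{\varrho(v)}{z-v}dv$ has boundary value $V'-i\pi\varrho$ above the support, and $w(z)^2\cG(z)^3=\ell^2/z+O(|z|^{-2})$ at infinity. Integrating this function around the support gives $\int w^2(3V'^2\varrho-\pi^2\varrho^3)=\ell^2$. Substitute this into the display.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:typical}}

(a) By Theorem~\ref{thm:ensemble}, very likely $I+\ell\Xi\succ0$ and $\|\Xi\|_{op}=O(1)$. The matrix $W=U^\top U$ has the same spectrum as $I+\ell\Xi$, so \eqref{eq:G} bounds $G(U)$. Replacing $U$ by $U(I+E)$ changes $(W-I)/\ell$ by $(E^\top W+WE+E^\top WE)/\ell$. The spectra stay in a fixed compact set, so we may cut off $V$, $V'$ and $uV'(u)$ outside it and apply Lemma~\ref{lem:matfun}. This gives the claims about $G$. The expansion of $\log f$ follows in the same way from
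\[
\log f(U)=\mathrm{const}-d\Tr V\big(\tfrac{U^\top U-I}\ell\big)+2\sum_j(d-j+1)\log U_{jj}.
\]

(b) We use matrix Bernstein \cite{Tro12}. It states that a sum of independent centered symmetric $D\times D$ matrices, each of norm at most $K$ and with total variance of norm at most $v$, has norm $O(\sqrt{vt}+Kt)$ except with probability $2De^{-t}$. We take $t=\Lambda^3$, after truncating to the very likely events $\|X_j\|^2\le\Lambda^Cd$ and $|\xi_j|\le\Lambda^C$. The truncation changes the means negligibly.

Since $R$ is regular, the pilot matrix is $I+O_\prec(\sqrt{d/\gamma})$ in operator norm. Lemma~\ref{lem:chol} gives the first bound.

For the second, write $s_j=L_0^{-1}Y_jL_0^{-\top}+\bar s$, where $Y_j=X_jX_j^\top-I$ and $\bar s=L_0^{-1}L_0^{-\top}-I$. Then $|R_1|\,\|\bar s\|_F^2\prec d^2$. Viewed as vectors in $\BR^{d^2}$, the $Y_j$ have squared norm $O_\prec(d^2)$ and covariance at most $2I$. So $\|\sum_jY_j\otimes Y_j\|_{op}\prec\gamma+d^2\lesssim d^2$.

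For the third, the variables $\psi_j=(\log k)'(\xi_j)$ are centered, subgaussian and independent of the data. Hence $\sum_j\psi_j\prec\sqrt\gamma$ and $\|\sum_j\psi_jX_jX_j^\top\|_{op}\prec\sqrt{\gamma d}$.

(c) Condition on $Q$ and $L_0$. For each vector $q$ in an orthonormal eigenbasis of $Q$, we have $\langle q,L_0^{-1}X_j\rangle\prec1$. Hence $\Delta_j\prec\|Q\|_*/\gamma\prec1/d$, and $\|\Delta\|_2\prec\sqrt\gamma/d=\varsigma$. The sum in question is $\sum_j\psi_j\Delta_j+O(\|\Delta\|_2^2)$. Since $(\psi_j)_{j\in T}$ is independent of $\Delta$, the subgaussian tail bound shows that it is $O_\prec(\varsigma)$. \qed

\end{document}
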